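\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dlog}{dlog}

\title{Uniform klt reduction for Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that a family of klt Fano varieties over a base of any dimension extends, after an alteration of bounded degree, to a flat family over a smooth projective base all of whose fibres are klt Fano varieties. The bound depends only on the dimension. Li and Xu proved the existence of such an extension over curves, with no bound on the degree.
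\end{abstract}
\maketitle

\section{Introduction}

The ground field $k$ is algebraically closed of characteristic zero.

Given a family of varieties, one would like to complete it, after a base change, without leaving the class to which its general member belongs. Li and Xu \cite{LX14} showed that this is possible for klt Fano varieties when the base is a curve. Their theorem leaves two problems.

The first is to treat bases of higher dimension. Weak semistable reduction \cite{AK00} produces reducible fibres, and one has to single out a component in all directions of the base at once. The second is to bound the degree of the base change. For semistable reduction of curves, or of abelian varieties, there is a bound in terms of the genus, or of the dimension. But klt Fano varieties of a given dimension $\ge2$ do not form a bounded family. Properness of K-moduli spaces \cite{BHLX21,LXZ22} gives good limits in the K-semistable case, but these limits require base changes of unbounded degree, already for surfaces (Example \ref{exa:K}).

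In this paper we solve both problems. For a finite set $\mathfrak R\subset[0,1]\cap\Q$, put $\Phi(\mathfrak R)=\{1-r/m\mid r\in\mathfrak R,\ m\in\N\}$.

\begin{thm}\label{thm:main}
For $n\in\N$ and a finite set $\mathfrak R\subset[0,1]\cap\Q$ there is $N=N(n,\mathfrak R)$ with the following property. Suppose $X\to Z$ is a contraction with generic fibre $F$, and $B_F$ is a boundary on $F$, where
\begin{itemize}
\item $\dim X=n$ and $\dim Z>0$,
\item the non-zero coefficients of $B_F$ are in $\Phi(\mathfrak R)$, and
\item $(F,B_F)$ is klt and $-(K_F+B_F)$ is ample.
\end{itemize}
Then there are an abelian extension $K'/k(Z)$ of degree at most $N$, a smooth projective variety $Z'$ with function field $K'$, a pair $(Y,B_Y)$ and a flat projective morphism $Y\to Z'$ such that
\begin{enumerate}
\item the generic fibre of $(Y,B_Y)\to Z'$ is $(F,B_F)_{K'}$,
\item $-(K_Y+B_Y)$ is ample over $Z'$, and
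\item every closed fibre $Y_z$ is a normal variety not contained in $\Supp B_Y$, and $(Y_z,B_Y|_{Y_z})$ is klt.
\end{enumerate}
\end{thm}

\begin{rem}
(1) No bound is imposed on the volume, the Cartier index or the minimal log discrepancy of $F$. Some condition on the coefficients is necessary (Example \ref{exa:coeff}). Our $N$ is not explicit.

(2) When $\dim Z>1$, we do not know an earlier proof of the existence of $Y\to Z'$ in this generality, even with $K'$ of arbitrary degree.

(3) Birkar \cite{Bi23} and Birkar--Chen \cite{BC24} bound the multiplicities of fibres of Fano fibrations that are $\epsilon$-lc, respectively vertically $\epsilon$-lc. The support of such a fibre need not be lc, so removing its multiplicities does not give klt reduction.
\end{rem}

A given complement can be carried along.

\begin{thm}\label{thm:CY}
Fix $n,p\in\N$. In Theorem \ref{thm:main}, replace the condition on the coefficients by the following: $B_F$ is rational, and we are given $B_F^+\ge B_F$ with $(F,B_F^+)$ lc and $p(K_F+B_F^+)\sim0$. Then the conclusion holds with $N=N(n,p)$. In addition, the closure $B_Y^+$ of $B^+_F$ satisfies $K_Y+B_Y^+\sim_\Q0/Z'$, and every $(Y_z,B_Y^+|_{Y_z})$ is lc.
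\end{thm}

Over a curve, the proof also gives a model with no base change.

\begin{cor}\label{cor:curve}
In the setting of Theorem \ref{thm:main}, assume $Z$ is a smooth projective curve. Then $(F,B_F)$ is the generic fibre of some $(Y,B_Y)\to Z$ with $-(K_Y+B_Y)$ ample over $Z$, such that every closed fibre is of the form $mE$, where $E$ is prime, $(Y,B_Y+E)$ is plt, and $m\le N(n,\mathfrak R)$.
\end{cor}

Here is the idea. The variety $F\setminus\Supp(B_F^+-B_F)$ is affine. We look for finitely many regular functions on it which break the tie among the lc places of $B_F^+$ over every divisorial valuation of $k(Z)$, and which select a place of bounded multiplicity. If some regular function vanishes along a horizontal lc place, we restrict to a divisor. Failing that, if a non-constant one has order zero along such a place, we factor the fibration. In the remaining case the affine variety has a bounded compactification, and the selected place is determined by linear equations with bounded coefficients.

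Tie-breaking and the connectedness principle are standard tools, due to Kawamata, Koll\'ar and Shokurov. Log discrepancies over a valuation of the base form the weight function of \cite{MN15}, and preimages of Gauss valuations are studied in \cite{Du12}. Induction on the relative dimension through the generalised pair on an intermediate base is taken from \cite{Bi23,BC24}. For special valuations on affine log Calabi--Yau varieties see also \cite{Liu26}.

\section{Preliminaries}

Our terminology is that of \cite{KM98}, and of \cite{BZ16} for generalised pairs. All divisors have rational coefficients. We use the results of \cite{BCHM10} on extraction of divisors, on good minimal models for klt pairs with big boundary, and on the MMP for any divisor on a variety of Fano type.

\subsection{Complements, boundedness and local stability}\label{ss:cited}
We need the following results.

(a) \cite[Theorem 1.8]{Bi19}. Suppose $Y\to U$ is a Fano type contraction, $\dim U>0$, $(Y,T)$ is lc with coefficients in $\Phi(\mathfrak R)$, and $-(K_Y+T)$ is nef over $U$. Then near the fibre over any point there is $\Omega\ge T$ with $(Y,\Omega)$ lc and $q(K_Y+\Omega)\sim0$, where $q$ depends only on $\dim Y$ and $\mathfrak R$.

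(b) \cite[Theorem 1.1]{Bi21}. For fixed dimension and $\epsilon>0$, projective varieties $F$ carrying an $\epsilon$-lc pair $(F,\Gamma)$ with $-(K_F+\Gamma)$ nef and big are bounded. On klt members of a bounded family, effective integral $\Q$-Cartier divisors of bounded degree have bounded Cartier index \cite[Lemma 2.24]{Bi19}.

(c) \cite[Corollary 4.55]{Ko23}. Let $g\colon Y\to Z$ be a contraction with $Z$ smooth. If $(Y,B+g^*\Sigma)$ is lc for every snc divisor $\Sigma$ on an open subset of $Z$, then $g$ is flat with reduced fibres, and $\Supp B$ contains no component of a fibre.

\subsection{Calabi--Yau fibrations}
A \emph{Calabi--Yau fibration} $(X,B+M)\to Z$ is a contraction of normal projective varieties, with $\dim Z>0$, and a generalised sub-pair such that $K_X+B+M\sim_\Q0/Z$. Write $K=k(Z)$. By a \emph{valuation} we mean a positive rational multiple of a divisorial valuation. We write $a(v)$ for its log discrepancy, extended by homogeneity. Any other model of the fibration carries a crepant structure, with the same function $a$.

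A valuation is \emph{horizontal} if it is trivial on $K$. It is an \emph{lc place} if $a(v)=0$. Let $P$ be a prime divisor over $Z$, with local ring $\OO_P$. We say $v$ is \emph{over $P$} if $v|_K=\ord_P$. Then $v=\frac1m\ord_E$ for a prime divisor $E$ over $X$, and $m$ is the \emph{multiplicity} of $v$.

Suppose that on the generic fibre $B$ is effective and the pair is generalised lc. Put
\[
b(P)=\min\{a(v)\mid v\text{ is over }P\},
\]
and call $v$ \emph{minimal} if it attains this minimum. The canonical bundle formula (\cite{Fi20}, \cite[Theorem 11.4.4]{CHLX23}) says that $b$ is the log discrepancy function of a generalised sub-pair $(Z,B_Z+M_Z)$ with
\[
K_X+B+M\sim_\Q f^*(K_Z+B_Z+M_Z).
\]
Negative vertical coefficients cause no difficulty, as we can add a pullback from $Z$. On a sufficiently high smooth model $Z$ the moduli part \emph{descends}, so that $b(P)=a(P,Z,B_Z)$ for all $P$.

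\subsection{Marked fibrations}
\begin{defn}
A \emph{marked fibration} is a Calabi--Yau fibration with a reduced divisor $D$ on its generic fibre $F$ such that
\begin{itemize}
\item on $F$ the pair is generalised lc, $B\ge0$ and $D\subseteq\Supp B$,
\item the ring $R=H^0(F\setminus D,\OO_F)$ has fraction field $k(X)$, and
\item some $h_0\in R$ satisfies $v(h_0)<0$ for every horizontal lc place $v$.
\end{itemize}
It has \emph{index $p$} if $a(\ord_E)\in\frac1p\Z$ for every prime divisor $E$ over $X$.
\end{defn}

When we pass to higher models of $X\to Z$, the letter $F$ keeps denoting this distinguished generic fibre.

As $R$ generates $k(X)$, the divisor $D$ is big, and each prime divisor of $F$ outside $D$ lies in the zero locus of a non-zero element of $R$. So any divisor on a higher model is linearly equivalent to a divisor $G$ whose trace on $F$ is at most a multiple of $D$. For small $\epsilon>0$, the boundary $B+\epsilon\dv h_0$ on $F$ is big and generalised klt. Hence $F$ is of Fano type.

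We may therefore $\Q$-factorialise $F$, extract a horizontal lc place and add it to $D$, or run an MMP on an effective divisor supported in $D$. These operations keep the set of prime divisors outside $D$. So they give marked fibrations with the same $a$ and $R$.

\begin{lem}\label{lem:model}
Consider a marked fibration that is generalised sub-klt over an open set $U\subseteq Z$. Let $W\to U$ be a higher model and $\mathcal K$ a finite set of prime divisors on $W$. Assume that
\begin{itemize}
\item horizontal members of $\mathcal K$ are exceptional over $F$,
\item divisors outside $\mathcal K$ have non-negative coefficient in $B_W$, and positive coefficient if they are horizontal and exceptional over $F$, and
\item each prime divisor of $U$ is dominated by a divisor outside $\mathcal K$.
\end{itemize}
Then there is a birational contraction $W\dashrightarrow Y/U$ contracting exactly $\mathcal K$, with $Y$ $\Q$-factorial and of Fano type over $U$.
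\end{lem}
\begin{proof}
Enlarging $\mathcal K$ by exceptional divisors, we can assume $W$ is a log resolution on which $M$ descends. Strictly increase the coefficients of the members of $\mathcal K$ to numbers in $(0,1)$, obtaining $B_W+G$. This boundary contains the transform of $D$ and all horizontal exceptional divisors, so it is big over $U$. Hence $B_W+G+M_W\sim_\Q\Gamma/U$ for a big klt boundary $\Gamma$, and $K_W+\Gamma\sim_\Q G/U$.

A rational function with poles only along $G$ lies in $K$, and then it is regular on $U$. The same holds over open subsets of $U$. So $G$ is contracted on a good minimal model $Y$ of $(W,\Gamma)$, and no other divisor is. Finally $(Y,\Gamma_Y)$ is klt and Calabi--Yau over $U$, with big boundary.
\end{proof}

\subsection{Toroidal models}\label{ss:tor}
By \cite[Theorem 2.1, Proposition 4.4]{AK00} (see \cite[Theorem 2.2]{ACSS21}), any contraction is birationally dominated by an equidimensional toroidal contraction $f\colon(X,\Delta)\to(Z,\Sigma)$. Here $(Z,\Sigma)$ is log smooth, $X$ has toric quotient singularities, and $\Delta$ contains the exceptional divisors and any prescribed divisors. We always assume that $M$ descends to $X$ and that $\Supp B\subseteq\Delta$.

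For a prime divisor $P$ over $Z$, let $X_P$ be the normalised base change to $\OO_P$. It is toroidal, with boundary the preimage of $\Delta$ together with the closed fibre, because log smoothness is stable under base change \cite{Ka94}. Its toroidal valuations over $P$ are the rational points of a finite polyhedral complex $\Pi_P$. The local toric charts give the following facts.
\begin{enumerate}
\item For $v$ over $P$ we have $a(v,X,\Delta)\ge a(P,Z,\Sigma)$, with equality exactly when $v\in\Pi_P$. Every $v$ has a retraction in $\Pi_P$ with the same values on toroidal divisors. In particular minimal valuations lie in $\Pi_P$.
\item Each cell of $\Pi_P$ is the fibre of a cone of $(X,\Delta)$ over the point $(\ord_P\Sigma_i)_i$. For $G$ supported in $\Delta$, the function $v(G)$ on the cell is the restriction of the linear function which $G$ defines on the cone.
\item The centre on $X$ of $v\in\Pi_P$ is a generic point of the fibre of a stratum of $(X,\Delta)$ over the generic point of the centre of $P$.
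\item If $\ord_P\Sigma=0$, then $\Pi_P$ has a single vertex, of multiplicity one.
\end{enumerate}
Since there are finitely many cones, (2) has two consequences that are uniform in $P$. The edges of the $\Pi_P$ have finitely many directions in these cones. Also, for $G$ supported in $\Delta$ there is a constant $c$ with $|v(G)|\le c\ord_P\Sigma$ at every vertex $v$ of every $\Pi_P$.

\subsection{Special systems}
Fix a marked fibration. A \emph{system} is a sequence $\mathbf V=(V_1,\dots,V_r)$ of non-zero finite-dimensional $k$-subspaces of $R$. A function stands for the line it spans. Put $v(V_i)=\min_{h\in V_i}v(h)$ and
\[
\varphi(v)=\bigl(-a(v),v(V_1),\dots,v(V_r)\bigr).
\]
Vectors are always ordered lexicographically.

\begin{defn}
The system is \emph{proper} if $\varphi(v)<0$ for every horizontal lc place $v$. A valuation over $P$ is \emph{optimal} if it maximises $\varphi$ among valuations over $P$. The system is \emph{$N$-special} if it is proper and over every $P$ there is exactly one optimal valuation, whose multiplicity is at most $N$.
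\end{defn}

On a high model, $V_i$ generates a line bundle $\OO(-\Theta_i)$. We call a toroidal model \emph{adapted} to $\mathbf V$ if this holds on it with $\Supp\Theta_i\subseteq\Delta$. Then $\varphi$ is affine on the cells of $\Pi_P$. If $\mathbf V$ is proper, $\varphi$ decreases in every unbounded direction, so optimal valuations exist.

Take rational numbers $1\gg\epsilon_1\gg\dots\gg\epsilon_r>0$, and put
\[
B_\epsilon=B+\sum\epsilon_i\Theta_i,\qquad M_\epsilon=M-\sum\epsilon_i\Theta_i.
\]
This is a Calabi--Yau fibration with log discrepancy $a_\epsilon(v)=a(v)-\sum\epsilon_iv(V_i)$. On $F$, the divisor $B_\epsilon$ is effective, has $D$ in its support, and is $\ge B$ outside $D$. If $\mathbf V$ is proper, the new generic fibre is generalised klt.

We recall the connectedness principle in the form we need.

\begin{lem}\label{lem:conn}
Let $O$ be $K$ or $\OO_P$, and let $(W,\Gamma)$ be a sub-pair projective over $O$ with $-(K_W+\Gamma)$ nef and big. Assume that every rational function with poles only along the negative part of $\Gamma$ lies in $O$. Then the non-klt locus is connected.
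\end{lem}
\begin{proof}
Pass to a log resolution, and put $Q=\lceil-\Gamma^{<1}\rceil$ and $T=\lfloor\Gamma^{\ge1}\rfloor$. By Kawamata--Viehweg vanishing, $O=H^0(W,Q)$ surjects onto $H^0(T,Q|_T)$. Each connected component of $T$ gives a non-zero direct summand, but a cyclic module over a local ring is indecomposable.
\end{proof}

\begin{lem}\label{lem:local}
Let $\mathbf V$ be proper, and suppose each $V_i$ generates a monomial fractional ideal on $X_P$. If $\varphi$ has a strict local maximum on $\Pi_P$ at a rational point $v$, then $v$ is the only optimal valuation over $P$.
\end{lem}
\begin{proof}
Take a projective toroidal resolution $W\to X_P$ on which these ideals are invertible and $v$ corresponds to a component $E$ of the closed fibre $W_0$. Choose $\epsilon$ so that $-a_\epsilon$ and $\varphi$ order the vertices in the same way, and so that the generic fibre is generalised klt. Adding a multiple of $W_0$, assume $E$ has coefficient one in $B_\epsilon$. Every other component meeting $E$ then has coefficient $<1$. If the claim fails, another component of $W_0$ has coefficient $\ge1$, so the non-klt locus is disconnected.

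Choose an ample $G$ on $W$ whose trace on $F$ is at most a multiple of $D$. For $0<\delta\ll\delta'\ll1$, the sub-boundary $\Gamma=B_\epsilon-\delta G+\delta'W_0$ has the same non-klt locus, and $-(K_W+\Gamma)\sim_\Q M_\epsilon+\delta G$ is ample. Its negative components are either horizontal and exceptional over $F$, or vertical and different from $E$. This contradicts Lemma \ref{lem:conn}.
\end{proof}

\begin{lem}\label{lem:uniform}
If $\mathbf V$ is $N$-special, then $\epsilon$ can be chosen so that, for every $P$, the optimal valuation over $P$ is the only minimal valuation for $a_\epsilon$.
\end{lem}
\begin{proof}
On an adapted toroidal model, the optimal valuation is a vertex of $\Pi_P$, and $\varphi$ strictly decreases along each edge leaving it. Only finitely many edge directions occur as $P$ varies. So we can choose $\epsilon$ such that $a_\epsilon$ strictly increases along all these edges. Apply Lemma \ref{lem:local} to $a_\epsilon$ and the trivial system $(k)$.
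\end{proof}

\subsection{Gauss valuations}
Let $\eta$ be a rational $q$-canonical form on $F$. Given $P$, choose a uniformiser $t$ and a form $\theta$ such that $dt\wedge\theta$ generates the canonical sheaf at $P$. For $v$ over $P$, let $\wt_\eta(v)$ be its log discrepancy with respect to the sub-boundary
\[
-\tfrac1q\dv\bigl(\eta\wedge(\dlog t\wedge\theta)^{\otimes q}\bigr).
\]
This is unchanged when $v$ is extended through a finite extension of $K$, and $\wt_{u\eta}(v)=\wt_\eta(v)+v(u)/q$.

Let $y=(y_1,\dots,y_d)$ be a transcendence basis over $K$. We say $v$ is \emph{Gauss} for $y$ if $v(\sum c_Iy^I)=\min v(c_Iy^I)$ for all polynomials over $K$. Write $\wt_y$ for the weight of $\dlog y=\dlog y_1\wedge\dots\wedge\dlog y_d$. Restricting to $K(y)$ shows that $\wt_y(v)\ge0$, with equality exactly when $v$ is Gauss for $y$.

\begin{lem}\label{lem:gauss}
For each $r$ there is $c$ with the following property. Let $\bar F\subseteq\PP^r_K$ be normal and geometrically integral of degree $\le r$. Let $(X,\Omega)$ be a sub-pair, projective over an open set $U\subseteq Z$, whose generic fibre is sub-lc and birational to $\bar F$. Assume $K_X+\Omega\sim_\Q0/U$, and that the support of the trace of $\Omega$ on $\bar F$ has degree $\le r$.

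Then there are an extension $K'/K$ of degree $\le c$ and finitely many transcendence bases of $K'(\bar F)/K'$, consisting of quotients of forms of degree $\le c$, such that every extension to $K'(\bar F)$ of a minimal valuation of $(X,\Omega)$ is Gauss for one of them.
\end{lem}
\begin{proof}
Choose a hypersurface section $H$ of $\bar F$ of bounded degree containing the singular locus and the support of $\Omega$. Then $(\bar F,H)$ is a $K$-point of a parameter scheme $T$ of finite type depending only on $r$. By Noetherian induction, we may assume $T$ is integral and treat only points of a dense open subset.

Apply weak semistable reduction \cite[Theorems 0.3 and 2.1]{AK00} to the universal family. We obtain a projective alteration $T'$ of a compactification of $T$ and a projective model $\mathcal Y\to T'$ that is toroidal and flat, has reduced fibres, and has the preimage of $H$ in its boundary. Cover $\mathcal Y$ by finitely many open sets on each of which the relative log canonical sheaf is generated by some $\dlog y$. Shrink $T$ so that $T'\to T$ is finite over it and avoids the boundary, the fibres of $\mathcal Y$ are birational to those of the universal family, and the $y_i$ restrict to non-zero quotients of forms of bounded degree. Our point lifts to a $K'$-point of $T'$ with $[K':K]$ bounded.

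Take $\eta$ with divisor $-q\Omega$ on the generic fibre. Over each $P$, the functions $\wt_\eta$ and $a(\cdot,X,\Omega)$ differ by a constant. Let $v$ extend a minimal valuation, let $\mu=\wt_\eta(v)$, and let $O'$ be the valuation ring of $v|_{K'}$. The $K'$-point extends to $O'$, and $\mathcal Y_{O'}$ is normal. Near the centre of $v$ write $\eta=u\cdot(\dlog y)^{\otimes q}$.

The function $u$ has no horizontal poles, since $\eta$ has at most log poles along the boundary and is regular elsewhere. A component $w$ of the closed fibre, normalised like $v$, has $\wt_y(w)=0$, so $w(u)\ge q\mu$. By normality $v(u)\ge q\mu$. Thus $\wt_y(v)=\mu-v(u)/q\le0$, and $v$ is Gauss.
\end{proof}

\section{Proof of main results}

The results of the introduction will follow from a statement about generalised pairs.

\begin{thm}\label{thm:special}
For $n,p\in\N$ there is $N=N(n,p)$ such that every marked fibration of index $p$ with $\dim X\le n$ has an $N$-special system.
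\end{thm}

\begin{lem}\label{lem:reduce}
Theorem \ref{thm:special} implies Theorem \ref{thm:CY}.
\end{lem}
\begin{proof}
We can assume $X,Z$ are projective. Extend $B_F^+$ to a sub-boundary $B^+$ with $p(K_X+B^+)\sim0$. The divisor $B_F^+-B_F$ is ample, and its support $D$ contains all lc centres of $(F,B_F^+)$. So we have a marked fibration of index $p$. Take an $N$-special system and apply Lemma \ref{lem:uniform}. We get $(X,B_\epsilon+M_\epsilon)\to Z$, generalised klt on $F$ with $B_\epsilon\ge B_F$ there. Over each $P$ it has a unique minimal valuation $v_P$. This has multiplicity $\le N$ and is also minimal for $B^+$.

\emph{Step 1: the cover.} Take a toroidal model over $(Z,\Sigma)$ such that the moduli parts of both fibrations descend to $Z$. If $\ord_P\Sigma=0$, then $v_P$ has multiplicity one. Put $s=\dim Z$. Blowing up the strata of $\Sigma$ in order of increasing dimension, we can write $\Sigma$ as a sum of $s$ smooth, possibly disconnected, divisors.

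Kawamata's construction \cite[Theorem 1-1-1]{KMM87} extracts $s$ roots of order $N!$ for each of these divisors. It gives a smooth abelian cover $Z'\to Z$ of degree at most $(N!)^{s^2}$, with ramification index $N!$ along $\Sigma$. Pull both fibrations back to $Z'$. Minimal valuations upstairs are rescaled extensions of minimal valuations downstairs. So for $B_\epsilon$ there are finitely many over each divisor over $Z'$, and hence exactly one by Lemma \ref{lem:local}. By Abhyankar's lemma, those over prime divisors \emph{on} $Z'$ have multiplicity one. The moduli parts still descend. Subtracting pullbacks from $Z'$, we may assume that $b(P)=a(P,Z',0)$ for both fibrations and all $P$.

\emph{Step 2: the model.} The first fibration is now generalised sub-klt. Apply Lemma \ref{lem:model} to a high resolution, contracting the horizontal exceptional divisors and all vertical divisors except the minimal ones over prime divisors of $Z'$. The remaining vertical divisors have coefficient zero in both $B_\epsilon$ and $B^+$. Let $B_Y$ denote the closure of $(B_F)_{K'}$, and pass to the ample model $g\colon Y\to Z'$ of $-(K_Y+B_Y)$. Then (1) and (2) hold, $B_Y\le B_{\epsilon,Y}$, and the crepant transform $B_Y^+$ is horizontal.

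\emph{Step 3: the fibres.} Let $\Sigma'$ be an snc divisor on an open subset of $Z'$. For $v$ over $P$, the negativity lemma gives
\[
a(v,Y,B_Y+g^*\Sigma')\ \ge\ a_\epsilon(v)-\ord_P\Sigma'\ \ge\ a(P,Z',\Sigma')\ \ge\ 0 .
\]
Horizontal valuations have positive log discrepancy. So $(Y,B_Y+g^*\Sigma')$ is lc. It has at most one lc place over each lc place of $(Z',\Sigma')$, and no others. By \ref{ss:cited}(c), $g$ is flat with reduced fibres.

Now let $\Sigma'$ be given by a system of coordinates at a closed point $z$, and let $G$ be a component of $Y_z$. At the generic point of $G$ the morphism $g$ is smooth and $B_Y=0$. The monomial valuations there give an lc place over every lc place of $(Z',\Sigma')$ near $z$, so they are all the lc places. Thus $G=Y_z$, and $(Y,B_Y+g^*\Sigma')$ is dlt near $Y_z$ with minimal lc centre $Y_z$. Adjunction gives (3). In the same way $(Y,B_Y^++g^*\Sigma')$ is lc, so $(Y_z,B_Y^+|_{Y_z})$ is lc.
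\end{proof}

We prove Theorem \ref{thm:special} by induction on $d=\dim F$. In the next three lemmas we fix a marked fibration of index $p$ with $\dim X\le n$ and $d>0$, and assume the theorem in relative dimension $<d$ for all indices. \emph{Bounded} means bounded in terms of $n,p$.

\begin{lem}\label{lem:A}
Suppose $v(h)>0$ for some non-zero $h\in R$ and some horizontal lc place $v$. Then there is an $N$-special system with $N$ bounded.
\end{lem}
\begin{proof}
\emph{Step 1: choice of a divisor.} Normalise the horizontal lc places by $v(h_0)=-1$. They are monomial on a log resolution of $F$. So they are determined, up to finitely many choices, by their values on finitely many elements of $R$. Hence there are $h_1=h,h_2,\dots,h_l\in R$ such that $(v(h_i))_i$ attains its maximum at exactly one of them, a multiple of $\ord_S$. For $n_1\gg\dots\gg n_l>0$, the value of $h'=\prod h_i^{n_i}$ also attains its maximum only there, and this maximum is positive. A suitable product $g$ of positive powers of $h'$ and $h_0$ satisfies
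\[
\ord_Sg=0,\qquad v(g)<0\ \text{ for all horizontal lc places not proportional to }\ord_S .
\]

We may assume $F$ is $\Q$-factorial and $S$ is a component of $D$. Put $D_1=D-S$ and
\[
R_0=\{u\in R\mid\ord_Su\ge0\}=\bigcup_jH^0(F,jD_1).
\]
For $u\in R$ we have $uh^j\in R_0$ when $j\gg0$, so $D_1$ is big. Let $F'$ be its ample model; then $F'\setminus D_1=\Spec R_0$. The divisor $S$ is not contracted on $F'$. Otherwise $h_0$ would be regular in codimension one on $\Spec R_0$, and so would lie in $R_0$.

\emph{Step 2: adjunction.} The other lc places have centre in $D_1$, because $g\in R_0$. Thus for small $\delta>0$ the pair $(F',B-\delta D_1+M)$ is generalised plt, and its log canonical divisor is anti-ample. Replacing $M+\frac\delta2D_1$ by a suitable effective divisor, we get an ordinary plt log Fano pair with reduced boundary $S$. So $S$ is normal, and $H^0(S,\OO_S)=K$ by Nadel vanishing.

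Adjunction on a log resolution of a model over $Z$ gives a Calabi--Yau fibration with generic fibre $S$ and log discrepancies in $\frac1p\Z$. By \cite[Remark 4.8]{BZ16}, $B_S-\delta D_1|_S$ is effective, and it is generalised klt. Since $D_1|_S$ is ample, its support marks this fibration. Its ring is the image of $R_0$. By induction it has an $N'$-special system with $N'$ bounded. Lift bases of its members to get subspaces $V_1,\dots,V_r\subseteq R_0$ with $\ord_SV_i=0$.

We claim that $(v(V_i))_i\le0$ for every horizontal lc place $v$. If not, choose $\epsilon$ with $a_\epsilon(v)<0$ such that the perturbed pair on $S$ is generalised klt. For $0<\delta\ll\epsilon_r$, consider $(F',B_\epsilon-\delta D_1+M_\epsilon)$ on a log resolution containing $v$. There $S$ has coefficient one and meets no other component of coefficient $\ge1$, while $v$ gives such a component. This contradicts Lemma \ref{lem:conn}.

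\emph{Step 3: the system.} Choose $h_+\in R_0$ with $\ord_Sh_+=1$. Multiplying $h_0$ by a power of $h_+$ gives $h_-\in R$ with $\ord_Sh_-=-1$. Take a toroidal model adapted to $(V_1,\dots,V_r,g,h_+,h_-)$ on which $S$ is a boundary component. Choose $c\in\N$ such that
\[
|v(h_+)|+|v(h_-)|\le(c-1)\ord_P\Sigma
\]
at all vertices of all $\Pi_P$. Choose a divisor $A$ on $Z$ with $A$ and $A+c\Sigma$ free, and put
\[
V=h_+H^0(Z,A+c\Sigma)+h_-H^0(Z,A).
\]
For $v$ over $P$ we have
\[
v(V)=\min\{v(h_+)-c\ord_P\Sigma,\ v(h_-)\}-\ord_PA .
\]
The system $(V_1,\dots,V_r,g,V)$ is proper, by Step 2 and because $\ord_SV=-1$. Its members generate monomial ideals on every $X_P$.

If $\ord_P\Sigma=0$, properness shows that the single vertex of $\Pi_P$ is the only optimal valuation. It has multiplicity one.

Suppose $\ord_P\Sigma>0$. The cells of the complex of $S$ over $P$ are the quotients, by the direction $\ord_S$, of the cells of $\Pi_P$ which are unbounded in that direction. On these cells $a$ and the $v(V_i)$ are pulled back from the quotient. The optimal valuation $w$ on $S$, of multiplicity $m\le N'$, is a vertex. So it corresponds to a ray $\ell\subseteq\Pi_P$ with direction $\ord_S$.

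By the choice of $c$, there is an interior point $v$ of $\ell$ with $v(h_+/h_-)=c\ord_P\Sigma$. Along $\ell$ all entries of $\varphi$ but the last are constant, and the last has a strict maximum at $v$. At nearby points off $\ell$, the vector of the first $r+1$ entries is smaller, since $w$ is the only optimal valuation on $S$. By Lemma \ref{lem:local}, $v$ is the only optimal valuation over $P$.

The value group of $v$ is generated by its values on local monomials. Each of these is a power of $h_+$ times a monomial of order zero along $S$. On the latter, $v$ agrees with $w$ and so takes values in $\frac1m\Z$. In particular $v(h_+h_-)\in\frac1m\Z$. Since $v(h_+/h_-)\in\Z$, we get $2v(h_+)\in\frac1m\Z$. Therefore $v$ has multiplicity at most $2N'$.
\end{proof}

\begin{lem}\label{lem:B}
Suppose the hypothesis of Lemma \ref{lem:A} fails, but $\ord_Sh=0$ for some $h\in R\setminus K$ and some horizontal lc place $S$. Then there is an $N$-special system with $N$ bounded.
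\end{lem}
\begin{proof}
Extract $S$, and define $D_1$ and $R_0$ as above. After an MMP, $D_1$ is semi-ample. It defines a contraction $\pi\colon F\to F_1$ with $D_1=\pi^*H$, where $H\ge0$ is ample and $F_1\setminus\Supp H=\Spec R_0$. As $h\in R_0$, we have $\dim F_1>0$. As $\ord_S$ vanishes on $R_0\setminus\{0\}$, it is trivial on the function field of $F_1$, so $\dim F_1<d$. Extend $\pi$ to contractions $X\to X_1\to Z$.

The fibration $X\to X_1$ is marked by $D$ and has index $p$. By induction it has an $N'$-special system $\mathbf V'$. In particular, over each divisor over $X_1$ there is a minimal valuation of multiplicity $\le N'$. So the canonical bundle formula gives a Calabi--Yau fibration $X_1\to Z$ with log discrepancies in $\frac1{p\cdot N'!}\Z$.

We check that $\Supp H$ marks it. Its boundary on $F_1$ is effective and generalised lc. Each component of $H$ is dominated by a component of $D$, so it has positive coefficient. A horizontal lc place $w$ on $X_1$ is the restriction of one on $X$, hence $w\le0$ on $R_0\setminus\{0\}$. Being non-trivial, $w$ cannot have a centre on $\Spec R_0$. So all horizontal lc centres lie in $H$, and a general section of a large multiple of $H$ has a pole along each horizontal lc place. By induction, $X_1\to Z$ has an $N''$-special system $\mathbf V''$ in $R_0$, with $N''$ bounded.

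The poles of members of $\mathbf V'$ on $F\setminus D$ lie over a proper closed subset of $\Spec R_0$. So $u\mathbf V'$ is a system in $R$ for some non-zero $u\in R_0$. We claim $(\mathbf V'',u\mathbf V')$ is $N'N''$-special.

A horizontal lc place on $X$ either restricts to a horizontal lc place on $X_1$ or is horizontal over $X_1$. This gives properness. A valuation over $P$ is minimal exactly when its restriction $w$ to $X_1$ is minimal and it is minimal over $w$, after rescaling. Then $\mathbf V''$ selects $w$, and $u\mathbf V'$ selects one valuation over $w$, because $u$ has constant value on these. Multiplicities multiply.
\end{proof}

\begin{lem}\label{lem:C}
Suppose $v(h)<0$ for every $h\in R\setminus K$ and every horizontal lc place $v$; there may be no such places. Then there is an $N$-special system with $N$ bounded.
\end{lem}
\begin{proof}
\emph{Step 1: a bounded compactification.} We may assume $F$ is $\Q$-factorial and $D$ is nef and big. We arrange that $\ord_SD\ge1$ for all horizontal lc places $S$.

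If there are such places, the numbers $\ord_SD$ are positive with a common denominator. Choose $S$ for which this number is smallest. The nef b-divisor $\mathbf D$ determined by $D/\ord_SD$ has coefficient $\ge1$ along every lc place. Extract $S$. By hypothesis the multiples of $D-S$ have only constant sections, so an MMP contracts $D-S$. A further MMP makes $S$ nef and big. Now $D=S$ is the trace of $\mathbf D$. By the negativity lemma its pullbacks dominate $\mathbf D$, which gives what we wanted.

It follows that $(F,B-\frac1pD+M)$ is a generalised $\frac1p$-lc pair whose anti-log-canonical divisor $\frac1pD$ is nef and big. So there is an ordinary $\frac1{2p}$-lc weak log Fano pair on $F$. By \ref{ss:cited}(b), applied to general closed fibres, $F$ is bounded. Since $D\le pB$ and $M$ is pseudo-effective, $D$ has bounded degree, hence bounded Cartier index.

By \cite{Ko93}, a bounded multiple of $D$ defines a birational morphism onto a normal variety $\bar F\subseteq\PP^r_K$, with $r$ and $\deg\bar F$ bounded. We take affine coordinates $x_1,\dots,x_r\in R\setminus K$. The \emph{degree} of a rational function will mean the degree of its polar divisor on $\bar F$.

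\emph{Step 2: finitely many complements.} We construct finitely many sub-pairs $(X,\Omega)$ as in Lemma \ref{lem:gauss}, with support of bounded degree on $\bar F$, such that for each $P$ there is one of them for which every minimal valuation of $B+M$ over $P$ is minimal.

Take a toroidal model adapted to $x_1$ such that the moduli part descends to $Z$. Adding a pullback supported in $\Delta$, we may assume in this step that $b(P)=a(P,Z,\Sigma)$ for all $P$. Then $B\le\Delta$, and $v$ is minimal exactly when $v\in\Pi_P$ and $v(\Delta-B)=0$.

Fix a closed point $z$. On a neighbourhood $U$ of $z$, complete $\Sigma$ to a divisor $\Sigma_z$ given by a system of coordinates, and put $B'=B+f^*(\Sigma_z-\Sigma)$. For $0<\epsilon\ll\delta\ll1$, the sub-boundary $B'-\delta f^*\Sigma_z+\epsilon\dv x_1$ is sub-klt over $U$. Apply Lemma \ref{lem:model} to it. For $\mathcal K$ take the components of $\Delta$ which have coefficient $<1$ in $B$ and are vertical or exceptional over $F$.

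We get a Fano type model $Y\to U$ with $B'_Y\ge T:=\lfloor B'_Y\rfloor\ge0$. Run an MMP on the pseudo-effective divisor $-(K_Y+T)$. It is crepant for $B'+M$, so the pair with boundary $T$ stays lc. Apply \ref{ss:cited}(a) to the output and pull back. After shrinking $U$, we obtain an lc complement $\Omega\ge T$ on $Y$ of bounded index. Its support on $\bar F$ has bounded degree.

Denote its crepant transform on $X$ also by $\Omega$. The negative components of $\Omega$ lie in $\mathcal K$. So near the generic point of each lc centre of $B'$ we have $\Omega\ge B'$, and hence $\Omega=B'$ there because $\Omega$ is sub-lc. In particular, lc places of $B'$ are lc places of $\Omega$.

Let $b_\Omega$ be the function which $\Omega$ defines on the base. Its discriminant on $U$ is at least $\Sigma_z$. Thus $a(P,U,\Sigma_z)-b_\Omega(P)$ is the sum of two non-negative terms. One is the order of an effective divisor on $U$. The other is the order of an effective anti-nef divisor over $U$, namely the pullback of the trace of the moduli part minus the moduli part. Both vanish for the blow-up of $z$. By the negativity lemma \cite[Lemma 3.39]{KM98}, both divisors vanish over a neighbourhood of $z$. So, after shrinking $U$, the minimum of the log discrepancy over each $P$ is the same for $\Omega$ and for $B'+M$.

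Let $Z^\circ$ be the open stratum of $(Z,\Sigma)$ containing $z$. Consider a closed stratum of $(X,\Delta)$ which has image $\overline{Z^\circ}$ and is not contained in $\Supp(\Delta-B)$. It is equidimensional over $Z^\circ$, and the components of its fibre over $z$ are lc centres of $B'$. So none of them lies in $\Supp(\Omega-B')$. By semicontinuity of fibre dimension, the same holds over a neighbourhood of $z$ in $Z^\circ$. By \ref{ss:tor}(3), if $P$ is centred in this neighbourhood, then every minimal valuation over $P$ has the same log discrepancy for $\Omega$ as for $B'+M$. Hence it is minimal for $\Omega$. Finitely many such neighbourhoods cover all the strata of $Z$.

\emph{Step 3: the system.} Apply Lemma \ref{lem:gauss} to each of these $\Omega$. Each member of each resulting transcendence basis is a quotient of two polynomials in the $x_i$, of bounded degree, over a field $K'$ of bounded degree over $K$. Take the characteristic polynomials of all these numerators and denominators for the extension $K'(F)/K(F)$. Let $h_2,\dots,h_l\in R$ be their non-zero coefficients, and put $h_1=x_1$. The $h_j$ have bounded degree, although $l$ need not be bounded. The system $(h_1,\dots,h_l)$ is proper.

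Fix $P$. Any extension $v'$ of an optimal valuation is Gauss for one of our bases $y$. By Newton polygons, the values $v'(h_j)$ leave finitely many possibilities for $v'(y)$. A Gauss valuation of $K'(y)$ has finitely many extensions to $K'(F)$. So there are finitely many optimal valuations over $P$. By Lemma \ref{lem:local} there is exactly one, say $v$.

\emph{Step 4: slopes.} It remains to bound the multiplicity of $v$. Fix an extension $v'$ to $L=K'(F)$ which is Gauss for $y$, and put $\xi_0=v'(y)\in\Q^d$. For $\xi\in\Q^d$, let $\nu_\xi$ be the Gauss valuation of $K'(y)$ extending $v'|_{K'}$ with $\nu_\xi(y)=\xi$. Let $\mathcal W_\xi$ be the finite set of its extensions to $L$. The degrees $[K':K]$ and $[L:K'(y)]$ are bounded. So there is a bounded $e\in\N$ such that
\begin{equation}\label{eq:den}
\xi\in\tfrac1j\Z^d,\ w\in\mathcal W_\xi\quad\Longrightarrow\quad w(L^*)\subseteq\tfrac1{je}\Z .
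\end{equation}
It is therefore enough to bound the denominator of $\xi_0$.

By weak approximation, choose $u\in L$ with $v'(u)<w(u)$ for all other $w\in\mathcal W_{\xi_0}$. Let $W$ be a model of $L$ over the valuation ring of $v'|_{K'}$. We take it to be a log resolution of the pulled-back pair $(W,B_W+M_W)$, of the closed fibre, of the divisors of $u$ and the $h_j$, and of the sub-boundary $\Omega_y$ defining $\wt_y$. The union of the $\mathcal W_\xi$ is the set of suitably normalised vertical lc places of $\Omega_y$. So it is the set of rational points of a finite polyhedral complex. On each cell the map $w\mapsto w(y)$ is affine, and it is injective since its fibres are finite. The functions $a(w)$ and $w(h_j)$ are affine on cells.

We claim that on a $d$-dimensional cell these are affine functions of $\xi$ with bounded gradient, all of whose coefficients lie in $\frac1{ep}\Z$. The statement on the coefficients follows from \eqref{eq:den}, applied for all large $j$.

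For the gradient, let $g\in L^*$ and let $\sum_iQ_i(y)g^i=0$ be its irreducible equation over $K'$. By B\'ezout's theorem, $\deg Q_i\le c\deg g$ with $c$ bounded. For $w\in\mathcal W_\xi$, the value $w(g)$ is one of the numbers
\[
\frac{\nu_\xi(Q_i)-\nu_\xi(Q_{i'})}{i'-i}.
\]
So wherever $w(g)$ is affine, its gradient is at most a bounded multiple of $\deg g$. This settles the $h_j$.

On our complex we have $a(w)=w(\Omega_y-B_W)$, and $\Omega_y-B_W\sim_\Q M_W$ is relatively nef. Take a general very ample divisor $A$, a small $\delta>0$, and a general section $g$ of a sufficiently divisible multiple $j(\Omega_y-B_W+\delta A)$. Then $a(w)=-w(g)/j$ on the complex. On $\bar F$, the divisor $B_W$ is effective, and the positive part of $\Omega_y$ is reduced and supported on the zeros and poles of the $y_i$. Thus $(\deg g)/j$ is bounded. The claim follows.

\emph{Step 5: the denominator.} The images of the $d$-dimensional cells containing $v'$ cover a neighbourhood of $\xi_0$. Indeed, $\min_{w\in\mathcal W_\xi}w(u)$ is continuous in $\xi$, by the Newton polygon of $u$. So for $\xi$ near $\xi_0$ it is attained on a cell containing $v'$. Cells of smaller dimension have nowhere dense image and can be discarded.

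On each of these $d$-dimensional cells $\sigma$, the vector $\varphi$ is an affine function $\varphi_\sigma(\xi)$. Consider the linear equations $\varphi_\sigma(\xi)=\varphi_{\sigma'}(\xi)$, for all pairs of such cells. The point $\xi_0$ is a solution.

Suppose the solutions contained a rational line through $\xi_0$. The common value would be affine on this line, with a local maximum at $\xi_0$, and hence constant. This would give infinitely many extensions of optimal valuations, which is impossible. So $\xi_0$ is the only solution. By Step 4 and Cramer's rule, its denominator is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
If $d=0$, the only valuation over $P$ is $\ord_P$, and the trivial system is $1$-special. If $d>0$, one of Lemmas \ref{lem:A}, \ref{lem:B} and \ref{lem:C} applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:CY}]
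Theorem \ref{thm:CY} is a consequence of Theorem \ref{thm:special} and Lemma \ref{lem:reduce}. For Theorem \ref{thm:main}, apply \ref{ss:cited}(a) over a general point of $Z$ to obtain $B_F^+$ with $p$ bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curve}]
Take $B_F^+$ as in the last proof, and $B_\epsilon+M_\epsilon$ as at the beginning of the proof of Lemma \ref{lem:reduce}. Write $v_P=\frac1{m_P}\ord_{E_P}$. Adding multiples of fibres, we may assume that every $E_P$ has coefficient zero. By Lemma \ref{lem:model} we can contract all other vertical divisors and all horizontal exceptional divisors. Let $Y$ be the ample model of $-(K_Y+B_Y)$. Its fibres are $m_PE_P$, and $E_P$ is the only lc place of $(Y,B_\epsilon+E_P+M_\epsilon)$. As $B_Y\le B_\epsilon$, the pair $(Y,B_Y+E_P)$ is plt.
\end{proof}

\begin{exa}\label{exa:coeff}
Let $F=\PP^1$ over $k(t)$, and let $B_F=\frac3{2r}\{z^r=t\}$ with $r\ge2$. Consider a base change whose ramification index $e$ over $t=0$ is not divisible by $r$. The $r$ roots and their differences have valuation $1/r\notin\frac1e\Z$. So on any smooth model all the roots specialise to a single point, with total coefficient $3/2$. Thus klt reduction requires $r\mid e$.
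\end{exa}

\begin{exa}\label{exa:K}
For even $r\ge4$, consider the klt del Pezzo surface
\[
F=\{xy=z^r-tw^r\}\subset\PP(r/2,r/2,1,1).
\]
Geometrically it is a Galois cover of $\PP^2$ branched along four general lines with orders $2,2,r,r$. So it is K-polystable \cite{Fu21,LZ22}. A K-polystable variety is a closed point of the stack of K-semistable Fano varieties \cite{BX19}. Hence a K-semistable model of $F$ over $k[[t^{1/e}]]$ is a trivial family, and the Galois group of $k((t^{1/e}))$ acts trivially on the geometric class group. The $r$ components of $\{x=0\}$ have distinct classes, since the difference of any two has square $-2$. Thus K-semistable reduction requires $r\mid e$. In contrast, the fibre $\{xy=z^r\}$ is already klt.
\end{exa}

\begin{thebibliography}{BCHM10}
\bibitem[AK00]{AK00} D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000).
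\bibitem[ACSS21]{ACSS21} F. Ambro, P. Cascini, V. V. Shokurov and C. Spicer, \emph{Positivity of the moduli part}, arXiv:2111.00423.
\bibitem[Bi19]{Bi19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).
\bibitem[Bi21]{Bi21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).
\bibitem[Bi23]{Bi23} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.
\bibitem[BC24]{BC24} C. Birkar and B. Chen, \emph{Singularities on vertical $\epsilon$-log canonical Fano fibrations}, arXiv:2412.09382.
\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).
\bibitem[BZ16]{BZ16} C. Birkar and D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES \textbf{123} (2016).
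\bibitem[BHLX21]{BHLX21} H. Blum, D. Halpern-Leistner, Y. Liu and C. Xu, \emph{On properness of K-moduli spaces and optimal degenerations of Fano varieties}, Selecta Math. \textbf{27} (2021).
\bibitem[BX19]{BX19} H. Blum and C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. \textbf{190} (2019).
\bibitem[CHLX23]{CHLX23} G. Chen, J. Han, J. Liu and L. Xie, \emph{Minimal model program for algebraically integrable foliations and generalized pairs}, arXiv:2309.15823.
\bibitem[Du12]{Du12} A. Ducros, \emph{Espaces de Berkovich, polytopes, squelettes et mod\`eles}, Confluentes Math. \textbf{4} (2012).
\bibitem[Fi20]{Fi20} S. Filipazzi, \emph{On a generalized canonical bundle formula and generalized adjunction}, Ann. Sc. Norm. Super. Pisa \textbf{21} (2020).
\bibitem[Fu21]{Fu21} K. Fujita, \emph{K-stability of log Fano hyperplane arrangements}, J. Algebraic Geom. \textbf{30} (2021).
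\bibitem[Ka94]{Ka94} K. Kato, \emph{Toric singularities}, Amer. J. Math. \textbf{116} (1994).
\bibitem[KMM87]{KMM87} Y. Kawamata, K. Matsuda and K. Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. \textbf{10} (1987).
\bibitem[Ko93]{Ko93} J. Koll\'ar, \emph{Effective base point freeness}, Math. Ann. \textbf{296} (1993).
\bibitem[Ko23]{Ko23} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.
\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[LX14]{LX14} C. Li and C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014).
\bibitem[Liu26]{Liu26} Y. Liu, \emph{Special valuations and automorphisms of affine log Calabi--Yau varieties}, arXiv:2609.22737.
\bibitem[LXZ22]{LXZ22} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).
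\bibitem[LZ22]{LZ22} Y. Liu and Z. Zhu, \emph{Equivariant K-stability under finite group action}, Internat. J. Math. \textbf{33} (2022).
\bibitem[MN15]{MN15} M. Musta\c t\u a and J. Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. \textbf{2} (2015).
\end{thebibliography}
\end{document}
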